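\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Question}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{eg}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Ql}{\overline{\Q}_{\ell}}
\newcommand{\Fl}{\overline{\F}_{\ell}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\eps}{\varepsilon}
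\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Oddness of regular polarized Galois representations]{Oddness of regular polarized Galois representations and compatible systems of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a regular polarized weakly compatible system of $\ell$-adic representations of a totally real or CM field is totally odd if it is irreducible or pure. The rank is arbitrary. This removes the sign hypothesis from the potential automorphy theorems for compatible systems of Barnet-Lamb--Gee--Geraghty--Taylor and Patrikis--Taylor. It follows from an oddness theorem for a single Fontaine--Laffaille representation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a totally real or CM field. Whether an $\ell$-adic representation $r$ of $G_F$ is geometric is decided at the finite places. The Fontaine--Mazur conjecture predicts that an irreducible geometric representation is motivic, and Hodge theory then constrains its behavior at the infinite places. For example, a $2$-dimensional such representation of $G_{\Q}$ with distinct Hodge--Tate weights should have $\det r(c)=-1$, where $c$ is a complex conjugation. In higher dimension, an irreducible polarized (that is, essentially conjugate self-dual) representation has a sign at each infinite place, introduced by Bella\"iche and Chenevier \cite{BC}. It is called totally odd if all these signs are $+1$. The definitions are given in Section~\ref{sec-background}.

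\begin{Question}\label{Q}
Is every irreducible, regular, polarized geometric representation of $G_F$ totally odd?
\end{Question}

The conjectures of Fontaine--Mazur and Langlands predict a positive answer; see \cite[\S 8]{Ber}. For representations attached to polarized automorphic forms it is the main theorem of \cite{BC}. For an abstract representation one cannot simply appeal to the potential automorphy theorems of \cite{BLGGT} and \cite{PT}, since total oddness is one of their hypotheses.

In odd dimension the signs are $+1$ by linear algebra. Calegari \cite{Cal1,Cal2} treated dimension $2$, under local and residual hypotheses, by passing to the symmetric square; see \cite{CG} for the $2$-dimensional constituents of compatible systems. This method needs a regular representation of odd dimension built from $r$. There is no nonabelian one when the image of $r$ is Zariski dense in $\GSp_{2g}$ with $g\geq 3$. Here we answer Question~\ref{Q} in every dimension for irreducible compatible systems, and for single representations which are crystalline and residually irreducible at a large prime.

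\subsection{Main results}

We begin with a single representation.

\begin{Thm}\label{Thm-single}
Let $F$ be a totally real or CM field, and let $(r,\mu)$ be an $n$-dimensional polarized $\ell$-adic representation of $G_F$ which is unramified almost everywhere. Let $h\geq 0$ be an integer. Assume the following.
\begin{enumerate}
\item[(a)] The prime $\ell$ is unramified in $F$, and $\ell>4\max(n^2,h)+4$.
\item[(b)] The representation $r$ is crystalline above $\ell$. For each $\tau:F\hookrightarrow\Ql$, its $\tau$-Hodge--Tate weights are distinct and differ by at most $h$.
\item[(c)] The restriction $\overline r|_{G_{F(\zeta_\ell)}}$ is irreducible.
\item[(d)] The Galois closure of $\overline F^{\ker\ad\overline r}$ over $\Q$ does not contain $\zeta_\ell$.
\end{enumerate}
Then $(r,\mu)$ is totally odd.
\end{Thm}

\begin{Rmk}
Condition (d) follows from (c) when $\ell$ is large in terms of $n$ and $[F:\Q]$ (Lemma~\ref{Lem-center}). We do not assume that $\mu$ takes the same value on all complex conjugations; this is part of the conclusion. Regularity cannot be dropped, because there are even $2$-dimensional Artin representations.
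\end{Rmk}

For compatible systems, the local and residual hypotheses disappear.

\begin{Thm}\label{Thm-system}
Let $F$ be a totally real or CM field, and let $\{r_\lambda\}_\lambda$ be a regular weakly compatible system of representations of $G_F$. There is a set $\mathcal L$ of primes, of Dirichlet density one, with the following property. If $\lambda\mid\ell\in\mathcal L$, if $r$ is an irreducible subrepresentation of $r_\lambda$, and if $(r,\mu)$ is polarized for some character $\mu$, then $(r,\mu)$ is totally odd.
\end{Thm}

\begin{Cor}\label{Cor-main}
Let $F$ be a totally real or CM field. Let $\{(r_\lambda,\mu_\lambda)\}_\lambda$ be a regular polarized weakly compatible system of representations of $G_F$ which is irreducible or pure.
\begin{enumerate}
\item The pair $(r_\lambda,\mu_\lambda)$ is totally odd for every $\lambda$.
\item Over some finite Galois extension $F'/F$, totally real or CM according as $F$ is, the system is a direct sum of systems attached to regular algebraic cuspidal polarized automorphic representations.
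\item If $F$ is totally real and the system is irreducible, then $\tr r_\lambda(c)\in\{0,\pm1\}$ for every complex conjugation $c$.
\end{enumerate}
\end{Cor}

Thus the oddness hypothesis can be deleted from \cite[Theorem~5.4.1]{BLGGT}, from the main theorem of \cite{PT}, and from their consequences for $L$-functions. In particular, for any $g$, there is no irreducible regular compatible system $G_{\Q}\to\GSp_{2g}(\Ql)$ with even multiplier.

\subsection{Our approach to proving Theorem~\ref{Thm-single}}

We alter the sign modulo $\ell$. An odd dihedral representation $\overline s$ preserves both an alternating form and a symmetric form. The first has sign $+1$. The second has sign $-1$ exactly at the real places which split in the inducing quadratic field. We choose this field so that the symmetric form has the same signs as $r$, and we lift $\overline s$, with its \emph{alternating} form, to a regular geometric representation $s$.

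The tensor product $r\otimes s$ has the same signs as $r$. Its reduction, however, has a second polarization, which is totally odd. By \cite{BLGGT}, the reduction therefore has a potentially automorphic lift with the same Hodge--Tate weights as $r\otimes s$. The two lifts do not belong to a common polarized deformation problem. We compare them by the lifting theorem of \cite{ACC,MT}, which uses no polarization. It shows that $r\otimes s$ is potentially automorphic, and \cite{BC} then determines its signs.

\subsection{Our approach to proving Theorem~\ref{Thm-system}}

We check the hypotheses of Theorem~\ref{Thm-single}. Conditions (a) and (b) hold for large $\ell$, condition (c) holds for a density one set by \cite{BLGGT}, and (d) follows from a theorem of Larsen and Pink on finite linear groups. For Corollary~\ref{Cor-main}, we prove potential automorphy at one suitable prime and use it to find the signs at all the others.

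\subsection{Remark on our method}

Tensoring with a residually induced representation is a variant of Harris's trick \cite{Har}. Polarized automorphic forms were used as input to an unpolarized lifting theorem in \cite{ACC}, and by Matsumoto \cite{Mat}, whose work is the closest to ours. He proves potential automorphy for many essentially self-dual representations of CM fields, by inducing a twist so that the reduction becomes polarizable.

Where his theorem or Qian's ordinary potential automorphy theorem \cite{Qian} applies, it can also be combined with \cite{BC} to give cases of Question~\ref{Q}. We have not seen this recorded, and we use neither theorem. The new ingredient here is the dihedral representation of prescribed signature. It corrects an arbitrary collection of signs without leaving the Fontaine--Laffaille range. We do not settle Question~\ref{Q} for a general de Rham representation, or for a residually reducible one.

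\subsection{Outline of the paper}

Section~\ref{sec-background} contains the definitions and the automorphy theorems that we quote. Theorem~\ref{Thm-single} is proved in Section~\ref{sec-single}. Theorem~\ref{Thm-system} and Corollary~\ref{Cor-main} are proved in Section~\ref{sec-systems}.

\subsection{Notations and conventions}

Number fields lie in a fixed $\overline{\Q}$, and CM fields are imaginary. The maximal totally real subfield of $F$ is $F^+$. Every complex conjugation in $G_{\Q}$ lies in $G_{F^+}$. The character of a quadratic extension $M/k$ is $\delta_{M/k}$.

Representations are continuous, with coefficients in $\Ql$ or $\Fl$, and $\overline r$ is the semisimplified reduction of $r$. The cyclotomic character $\eps$ has Hodge--Tate weight $-1$. Frobenius elements are geometric. Given $\iota:\Ql\cong\C$ and a regular algebraic cuspidal automorphic representation $\pi$, we write $r_\iota(\pi)$ for its Galois representation, normalized as in \cite{BLGGT,ACC}.

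\section{Background on Galois representations}\label{sec-background}

Throughout this section, $F$ is totally real or CM.

\subsection{Polarized representations}

An $\ell$-adic representation is \emph{geometric} if it is unramified almost everywhere and de Rham above $\ell$. It is \emph{regular} if each multiset $\HT_\tau$ of Hodge--Tate weights has distinct elements.

\begin{Def}
Let $r$ be a representation of $G_F$ and $\mu$ a character of $G_{F^+}$, over a field of characteristic different from $2$. The pair $(r,\mu)$ is \emph{polarized} if, for some complex conjugation $c$, there is a perfect bilinear pairing with
\[
\langle r(g)x,\,r(cgc)y\rangle_c=\mu(g)\langle x,y\rangle_c\quad(g\in G_F),
\qquad \langle y,x\rangle_c=\sgn_c\cdot\langle x,y\rangle_c,
\]
where $\sgn_c=\pm1$. For another complex conjugation $c'$, the pairing $\langle x,r(cc')y\rangle_c$ has the same properties with respect to $c'$, and
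\begin{equation}\label{eqn-change}
\sgn_{c'}=\mu(cc')\sgn_c.
\end{equation}
The pair is \emph{totally odd} if the pairing can be chosen so that all these signs are $+1$.
\end{Def}

This is the definition of \cite[\S2.1]{BLGGT}, except that for CM fields they normalize $\mu$ by requiring $\mu(c)=-\sgn_c$. That can be arranged by multiplying $\mu$ by $\delta_{F/F^+}$, which changes neither the pairings nor the signs. We do so tacitly when quoting their results.

Suppose that $r$ is irreducible. By Schur's lemma, $(r,\mu)$ is polarized if and only if $r^c\cong r^\vee\otimes\mu$, and the pairing is unique up to a scalar. We then write $\sgn_c(r,\mu)$ for its sign. Signs multiply in an irreducible tensor product. They are unchanged by restriction to a larger totally real or CM field over which $r$ stays irreducible. If $\ell$ is odd and $\overline r$ is irreducible, then the stable lattice is unique up to scaling. Hence a multiple of the pairing is perfect on it, and
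\begin{equation}\label{eqn-reduction}
\sgn_c(\overline r,\overline\mu)=\sgn_c(r,\mu).
\end{equation}
Finally, $\mu|_{G_F}$ is a quotient of $r\otimes r^c$. So it is geometric, or crystalline above $\ell$, whenever $r$ is.

\begin{eg}\label{eg-forms}
Let $F$ be totally real. Suppose that $r$ preserves, with multiplier $\mu$, a perfect form $B$ such that $B(y,x)=\eta B(x,y)$. Then $\langle x,y\rangle_c=B(x,r(c)y)$ is a polarization of sign $\eta\mu(c)$. So it is totally odd if $B$ is alternating and $\mu(c)=-1$ for all $c$, or if $B$ is symmetric and $\mu(c)=1$ for all $c$.
\end{eg}

\subsection{Automorphy theorems}

We use the terms \emph{automorphic}, \emph{ordinarily automorphic} and \emph{potentially diagonalizable} for polarized representations as in \cite{BLGGT}. A representation of the Galois group of an unramified extension of $\Q_\ell$ is \emph{Fontaine--Laffaille} if it is crystalline and, for each $\tau$, its $\tau$-Hodge--Tate weights differ by at most $\ell-2$. Such representations are potentially diagonalizable \cite[Lemma~1.4.3]{BLGGT}, and so are their direct sums.

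\begin{Thm}[{\cite{BC}, \cite[Theorem~2.1.1]{BLGGT}}]\label{Thm-BC}
Let $\pi$ be a regular algebraic cuspidal representation of $\GL_N(\A_F)$ with $\pi^c\cong\pi^\vee\otimes(\chi\circ\Nm_{F/F^+}\circ\det)$. Here $\chi$ is an algebraic Hecke character of $F^+$ such that $\chi_v(-1)$ is independent of $v\mid\infty$. Then $(r_\iota(\pi),\eps^{1-N}r_\iota(\chi))$ is polarized and totally odd.
\end{Thm}

\begin{Thm}[{\cite[Theorems~4.2.1 and 4.5.1]{BLGGT}}]\label{Thm-pol}
Suppose that $\ell$ is unramified in $F$. Consider totally odd polarized pairs $(\rho,\mu)$ such that $\rho$ is geometric, regular and potentially diagonalizable above $\ell$, the restriction $\overline\rho|_{G_{F(\zeta_\ell)}}$ is irreducible, and $\ell\geq2(\dim\rho+1)$.
\begin{enumerate}
\item If $(\overline\rho,\overline\mu)$ is ordinarily automorphic, then $(\rho,\mu)$ is automorphic.
\item Any finitely many such pairs become automorphic over a common finite Galois extension $F'/F$. One can take $F'$ totally real or CM according as $F$ is, and linearly disjoint from any given finite extension of $F$.
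\end{enumerate}
\end{Thm}

These theorems are stated there for CM fields. The totally real case follows by adjoining a suitable imaginary quadratic field and applying solvable base change and descent \cite[Lemma~2.2.2]{BLGGT}.

\begin{Thm}[{special case of \cite[Theorem~4.3.1]{BLGGT}}]\label{Thm-lift}
Let $F$ be a CM field with $F/F^+$ unramified at all finite places. Let $\ell\geq 2(N+1)$ be unramified in $F$. Let $S$ be a finite set of finite places of $F^+$ which split in $F$, containing those above $\ell$. Choose a place $\widetilde v$ of $F$ above each $v\in S$.

Let $\mu$ be a geometric character of $G_{F^+}$ and let $\overline\rho:G_F\to\GL_N(\Fl)$, both unramified outside $S$. Suppose that $(\overline\rho,\overline\mu)$ is polarized and totally odd, and that $\overline\rho|_{G_{F(\zeta_\ell)}}$ is irreducible. For $v\in S$ let $\rho_v$ be a lift of $\overline\rho|_{G_{F_{\widetilde v}}}$, which is regular and Fontaine--Laffaille if $v\mid\ell$.

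Then $\overline\rho$ has a lift $\rho$, unramified outside $S$, such that $(\rho,\mu)$ is polarized and totally odd, and such that for $v\mid\ell$ the restriction $\rho|_{G_{F_{\widetilde v}}}$ is crystalline with the Hodge--Tate weights of $\rho_v$.
\end{Thm}

The last theorem has no self-duality hypothesis. A representation $\overline\rho$ of $G_F$ is \emph{decomposed generic} \cite[Definition~4.3.1]{ACC} if there is a prime $p\neq\ell$, split completely in $F$, such that at each $v\mid p$ the representation is unramified and its Frobenius eigenvalues satisfy $\alpha_i/\alpha_j\neq p$ for $i\neq j$.

\begin{Thm}[{\cite[Theorem~6.1.1]{ACC}, \cite[Theorem~1.2]{MT}}]\label{Thm-MT}
Let $\ell>N^2$ be unramified in $F$. Let $\rho:G_F\to\GL_N(\Ql)$ be unramified almost everywhere and crystalline above $\ell$. Assume the following.
\begin{enumerate}
\item[(i)] The representation $\overline\rho$ is irreducible, and $\overline\rho(G_{F(\zeta_\ell)})$ is adequate.
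\item[(ii)] It is decomposed generic, and $\overline\rho(\sigma)$ is scalar for some $\sigma\in G_F\smallsetminus G_{F(\zeta_\ell)}$.
\item[(iii)] There is a regular algebraic cuspidal representation $\pi$ of $\GL_N(\A_F)$, unramified above $\ell$, such that $\overline{r_\iota(\pi)}\cong\overline\rho$. Its weight $a$ satisfies $\HT_\tau(\rho)=\{a_{\iota\tau,i}+N-i\}_{1\leq i\leq N}$ for all $\tau$.
\item[(iv)] For all $\tau:F\hookrightarrow\C$, we have $a_{\tau,1}+a_{\tau c,1}-a_{\tau,N}-a_{\tau c,N}<\ell-2N$.
\end{enumerate}
Then $\rho\cong r_\iota(\Pi)$ for a regular algebraic cuspidal representation $\Pi$ of $\GL_N(\A_F)$.
\end{Thm}

By \cite{GHTT}, a finite irreducible subgroup of $\GL_N(\Fl)$ is adequate if $\ell\geq2(N+1)$.

\subsection{Weakly compatible systems}

We follow \cite[\S5.1]{BLGGT}. A \emph{weakly compatible system} of rank $n$ over a number field $D$ is a family of semisimple representations $r_\lambda:G_F\to\GL_n(\overline D_\lambda)$, indexed by the finite places of $D$, with the following properties. There is a finite set $S$ of places of $F$ such that, for $\lambda\mid\ell$:
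\begin{itemize}
\item if $v\notin S$ and $v\nmid\ell$, then $r_\lambda$ is unramified at $v$, and $r_\lambda(\Frob_v)$ has characteristic polynomial $Q_v\in D[X]$ independent of $\lambda$;
\item if $v\mid\ell$, then $r_\lambda$ is de Rham at $v$, and crystalline if $v\notin S$;
\item the multisets $H_\tau$ of Hodge--Tate weights, for $\tau:F\hookrightarrow\overline D$, are independent of $\lambda$.
\end{itemize}

The system is \emph{regular} if each $H_\tau$ has distinct elements. It is \emph{irreducible} if $r_\lambda$ is irreducible for all $\lambda$ above a density one set of primes. It is \emph{pure} of weight $w$ if the roots of $Q_v$ have absolute value $q_v^{w/2}$ in every complex embedding and $H_{\tau c}=w-H_\tau$. A \emph{polarized} system is a family of polarized pairs $(r_\lambda,\mu_\lambda)$ in which $\{r_\lambda\}_\lambda$ and $\{\mu_\lambda\}_\lambda$ are both weakly compatible.

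\begin{Prop}[{\cite[Proposition~5.3.2]{BLGGT}}]\label{Prop-res-irr}
Let $\{r_\lambda\}_\lambda$ be regular. For all $\ell$ in a set of density one, all $\lambda\mid\ell$ and all irreducible $r\subset r_\lambda$, the restriction $\overline r|_{G_{F(\zeta_\ell)}}$ is irreducible.
\end{Prop}

\section{Oddness of \texorpdfstring{$\ell$}{l}-adic representations}\label{sec-single}

Two of the quoted results need to be adjusted before we prove Theorem~\ref{Thm-single}. The extension in Theorem~\ref{Thm-pol}(2) may ramify at $\ell$, which Theorem~\ref{Thm-MT} does not allow. Also, Theorem~\ref{Thm-BC} assumes that $\chi_v(-1)$ is constant. We deal with these points in Sections~\ref{sec-split} and~\ref{sec-sign}. The main argument is in Section~\ref{sec-proof}.

\subsection{Potential automorphy with split primes}\label{sec-split}

We use a restriction of scalars argument due to Taylor; compare \cite[Appendix~A]{EG}.

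\begin{Prop}\label{Prop-split}
Let $F$ be a CM field. Let $\ell\geq4N+2$ be unramified in $F$, and suppose that the places of $F^+$ above $\ell$ split in $F$. Let $(\rho,\mu)$ be an $N$-dimensional totally odd polarized representation of $G_F$ which is geometric, regular and Fontaine--Laffaille above $\ell$. Suppose that $\overline\rho|_{G_{F(\zeta_\ell)}}$ is irreducible.

Let $\Sigma$ be a finite set of primes and $A$ a number field. Then there is a finite totally real Galois extension $L/\Q$, linearly disjoint from $A$, such that the primes of $\Sigma$ split completely in $L$ and $(\rho,\mu)$ is automorphic over $FL$.
\end{Prop}

We need the geometric step of \cite{BLGGT} in the form in which it is proved there.

\begin{Lem}[{\cite[proof of Theorem~3.1.2]{BLGGT}}]\label{Lem-Dwork}
Let $k$ be totally real, $A/k$ a finite extension and $\ell$ an odd prime. Let $\overline\theta:G_k\to\GSp_{2N}(\Fl)$ have multiplier $\overline\eps^{1-2N}$. There exist
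\begin{itemize}
\item a finite totally real abelian extension $K/k$ linearly disjoint from $A$, a finite extension $B/K$, and a prime $\ell'\neq\ell$;
\item a smooth geometrically connected curve $T/K$ with points over every real completion of $K$, and a finite \'etale map $t$ from $T$ onto an open subset of the affine line,
\end{itemize}
with the following property. Let $K'/K$ be a finite totally real extension linearly disjoint from $B$. Suppose that some $P\in T(K')$ satisfies
\begin{equation}\label{eqn-local}
v(t(P))<0\ \text{ for all }v\mid\ell,\qquad v(t(P))>0\ \text{ for all }v\mid\ell'.
\end{equation}
Then $\overline\theta|_{G_{K'}}$, with its multiplier, is ordinarily automorphic.
\end{Lem}

In the cited proof, $K$ is the compositum of $k$ with a real cyclotomic field, and $T$ is the cover $\widetilde T$ of the base of the Dwork family. Moret-Bailly's theorem is used there to produce a pair $(K',P)$. Automorphy is then deduced from the properties listed above.

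\begin{proof}[Proof of Proposition~\ref{Prop-split}]
Put $k=F^+$. Choose a place $u\nmid2\ell$ of $F$, split over $k$, at which $\rho$, $\rho^c$ and $\mu$ are unramified. By \eqref{eqn-change}, $\mu(c)$ is independent of $c$. So \cite[Lemma~A.2.5]{BLGGT} gives a character $\psi$ of $G_F$ with
\[
\psi\psi^c=(\mu^{-1}\eps^{1-2N})|_{G_F},
\]
whose restriction to inertia can be prescribed at $u$ and at one place above each $\ell$-adic place of $k$. At $u$ we require $\overline\psi^2$ to be ramified. At the chosen $\ell$-adic places we prescribe a large power of $\eps$.

Let $\theta=\Ind_{G_F}^{G_k}(\rho\otimes\psi)$. It is regular. Above $\ell$ it is a direct sum of Fontaine--Laffaille representations, and hence potentially diagonalizable. Since $\rho\otimes\psi$ is totally odd, $\theta$ is symplectic with multiplier $\eps^{1-2N}$ \cite[\S1.1]{BLGGT}. The two summands of $\overline\theta|_{G_{F(\zeta_\ell)}}$ are irreducible and differ on inertia at $u$. Moreover $F\not\subset k(\zeta_\ell)$, because $\ell$ is unramified in $F$. Thus $\overline\theta|_{G_{k(\zeta_\ell)}}$ is irreducible.

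Enlarge $A$ so that it is Galois over $\Q$ and contains $F(\zeta_\ell)$ and the splitting field of $\overline\theta$. Apply Lemma~\ref{Lem-Dwork}, and add $\ell$ and $\ell'$ to $\Sigma$. At each place of $K$ above $\Sigma$, the curve $T$ has a point over a finite extension of the completion, which we can take to satisfy \eqref{eqn-local} where relevant. By \cite[Lemma~4.1.2]{CHT}, there is a totally real solvable Galois extension $k_1/k$, linearly disjoint from $AB$, such that points of this kind exist over all completions of $K_1=Kk_1$ above $\Sigma$.

The variety $Y=\operatorname{Res}_{K_1/\Q}T_{K_1}$ is smooth and geometrically connected, and has real points. For $q\in\Sigma$, our local conditions define a nonempty open subset $\Omega_q$ of $Y(\Q_q)=\prod_{v\mid q}T(K_{1,v})$. Moret-Bailly's theorem \cite[Proposition~2.1]{HSBT} gives a totally real Galois extension $L/\Q$ and a point $P\in Y(L)$ such that:
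\begin{itemize}
\item $L$ is linearly disjoint from $ABK_1$;
\item each $q\in\Sigma$ splits completely in $L$, and $P\in\Omega_q$ under every embedding $L\hookrightarrow\Q_q$.
\end{itemize}

Put $K'=K_1L$. It is linearly disjoint from $B$ over $K$ and from $A$ over $k$. The point $P\in T(K')$ satisfies \eqref{eqn-local}. By Lemma~\ref{Lem-Dwork} and Theorem~\ref{Thm-pol}(1), $\theta$ is automorphic over $K'$. Automorphy passes from an induced representation to the inducing one, and is preserved by geometric twists \cite[Lemmas~2.2.4 and 2.2.1]{BLGGT}. So $(\rho,\mu)$ is automorphic over $FK'$. Finally, $FK'/FL$ is solvable and Galois, and $\rho|_{G_{FK'}}$ is irreducible. By solvable descent, $(\rho,\mu)$ is automorphic over $FL$.
\end{proof}

\subsection{The sign of an automorphic representation}\label{sec-sign}

\begin{Prop}\label{Prop-sign}
Let $F$ be a CM field and $\Pi$ a regular algebraic cuspidal representation of $\GL_N(\A_F)$. Suppose that $r_\iota(\Pi)$ is irreducible and that $(r_\iota(\Pi),\mu)$ is polarized, with $\mu$ geometric. Then this pair is totally odd.
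\end{Prop}

\begin{proof}
Write $\mu=\eps^{1-N}r_\iota(\chi)$ for an algebraic Hecke character $\chi$ of $F^+$. Strong multiplicity one gives $\Pi^c\cong\Pi^\vee\otimes(\chi\circ\Nm_{F/F^+}\circ\det)$. By Theorem~\ref{Thm-BC}, it is enough to show that $\chi_v(-1)$ is independent of $v\mid\infty$.

Let $b$ be a large multiple of the number of roots of unity in $F$. For a unit $x$ of $F$, the quotient $x/\overline x$ is a root of unity. Hence there is a Hecke character $\psi$ of $F$ with $\psi_v(z)=(z/\overline z)^b$ at every infinite place. Put $\Pi_1=\Pi\otimes(\psi\circ\det)$ and $\omega=\chi\cdot\psi|_{\A_{F^+}^\times}$. Then
\[
\Pi_1^c\cong\Pi_1^\vee\otimes(\omega\circ\Nm_{F/F^+}\circ\det),
\qquad \omega_v(-1)=\chi_v(-1).
\]

The parameter of $\Pi_v$ has the form $\bigoplus_i z^{p_i}\overline z^{q_i}$. The $p_i$ are distinct, the $q_i$ are distinct, and all lie in $\frac{N-1}{2}+\Z$. Since $b$ is large, the $2N$ numbers $p_i+b$ and $q_i-b$ are distinct. In particular $\Pi_1\not\cong\Pi_1^c$. So the automorphic induction $\Pi_2$ of $\Pi_1$ to $F^+$ \cite{AC,Hen} is cuspidal, regular, and C-algebraic or L-algebraic. It satisfies $\Pi_2\cong\Pi_2^\vee\otimes(\omega\circ\det)$. For such a representation over a totally real field, Patrikis \cite[Theorem~2.1]{Pat} proves that $\omega_v(-1)$ is independent of $v$.
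\end{proof}

\subsection{Proof of Theorem~\ref{Thm-single}}\label{sec-proof}

Let $(r,\mu)$ be as in the theorem. A perfect alternating pairing has even rank, so we may assume that $n$ is even. Put $N=2n$ and $m=h+1$. Condition (a) gives
\begin{equation}\label{eqn-bounds}
\ell>N^2,\qquad \ell\geq4N+2,\qquad \ell>4h+4.
\end{equation}
By (d) and the Chebotarev density theorem, there is a prime $p\neq\ell$ such that
\begin{equation}\label{eqn-p}
\begin{gathered}
p\not\equiv1\pmod\ell,\qquad p\text{ splits completely in }F,\\
\overline r\text{ is unramified with scalar Frobenius at every }v\mid p.
\end{gathered}
\end{equation}
This is our only use of (d).

If $F$ is totally real, we adjoin to it an imaginary quadratic field in which $\ell$, $p$ and all primes ramified in $\overline F^{\ker\overline r}$ split. This preserves (a), (b), (c), \eqref{eqn-p} and the signs. So we assume from now on that $F$ is CM, and we put $k=F^+$. By \eqref{eqn-change}, $\sgn_c(r,\mu)$ depends only on the real place of $k$ determined by $c$. Let $W$ be the set of real places where it is $-1$.

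\begin{Lem}\label{Lem-dihedral}
There are a quadratic extension $M/k$, split at the places above $\ell$, and a character $\overline\chi:G_M\to\Fl^\times$, such that $\overline s=\Ind_{G_M}^{G_k}\overline\chi$ has the following properties.
\begin{enumerate}
\item It is isomorphic to $1\oplus\overline\eps^{-m}$ at each place above $\ell$, and is trivial at each place above $p$.
\item The restriction of $\overline r\otimes\overline s$ to $G_{F(\zeta_\ell)}$ is irreducible.
\item It is polarized with respect to both $\det\overline s$ and $\delta_{M/k}\det\overline s$, and for all $c$
\[
\sgn_c(\overline s,\det\overline s)=1,\qquad
\sgn_c(\overline s,\delta_{M/k}\det\overline s)=\sgn_c(r,\mu).
\]
\end{enumerate}
\end{Lem}

\begin{proof}
Let $A_0$ be the Galois closure of $\overline F^{\ker\overline r}(\zeta_\ell)$ over $\Q$. By weak approximation, choose $M/k$ so that:
\begin{itemize}
\item the places in $W$ and the places above $\ell p$ split;
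\item the real places outside $W$ become complex;
\item some finite place which is unramified in $A_0/k$ ramifies.
\end{itemize}
The last condition makes $M$ linearly disjoint from $A_0$ over $k$. If $v$ splits in $M$, we write $v_1,v_2$ for the places above it. Choose a finite place $u\nmid2\ell p$ of $k$ which splits in $M$ and is unramified in $A_0$.

Finitely many local characters of finite order are always the components of a global character of finite order \cite[Lemma~4.1.1]{CHT}. Using Teichm\"uller lifts, we can therefore choose $\overline\chi$ so that:
\begin{itemize}
\item for $v\mid\ell$, it is trivial at $v_1$ and equal to $\overline\eps^{-m}$ at $v_2$;
\item it is trivial at all places above $p$;
\item for $v\in W$, it is trivial at $v_1$ and nontrivial at $v_2$;
\item it is ramified at $u_1$ and unramified at $u_2$.
\end{itemize}
Property (1) is then clear.

For (2), let $\overline\chi'$ be the conjugate of $\overline\chi$ over $k$. The representations $\overline r\otimes\overline\chi$ and $\overline r\otimes\overline\chi'$ of $G_{FM(\zeta_\ell)}$ are irreducible, by (c) and linear disjointness. They are not isomorphic, since only the first is ramified above $u_1$. The group $G_{F(\zeta_\ell)}$ interchanges them, which proves (2).

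For (3), note that $\overline s(c)$ has eigenvalues $1$ and $-1$ for every $c$. At the places in $W$ this holds by the choice of $\overline\chi$. At the other real places it holds because $c\notin G_M$. So $\det\overline s(c)=-1$. The determinant form $B$ is alternating with multiplier $\det\overline s$, and Example~\ref{eg-forms} gives the first sign.

Let $J$ act by $1$ and $-1$ on the two $G_M$-stable lines of $\overline s$. Then $J\overline s(g)=\delta_{M/k}(g)\overline s(g)J$. Hence $B(x,Jy)$ is a symmetric form with multiplier $\delta_{M/k}\det\overline s$. By Example~\ref{eg-forms}, its sign is $-\delta_{M/k}(c)$. This equals $-1$ exactly at the places in $W$.
\end{proof}

Fix $M$ and $\overline s$ as in the lemma. Let $\nu$ be the product of $\eps^{-m}$ with the Teichm\"uller lift of $\overline\eps^{m}\det\overline s$. Then $\nu$ is a character of $G_k$ lifting $\det\overline s$, and it equals $\eps^{-m}$ at each place above $\ell$.

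Let $A$ be the Galois closure over $\Q$ of the field generated by $A_0$, $M$ and the splitting field of $\overline s$. Let $\Sigma$ be a finite set of primes containing $\ell$, $p$, the primes ramified in $A$, and those above which $r$ or $\mu$ ramifies. Choose an imaginary quadratic field $E$ in which every prime of $\Sigma$ splits, and put $F_1=FE$. The field $E$ ramifies outside $\Sigma$, so it is linearly disjoint from $A$. Hence $\overline r\otimes\overline s$ and $\overline s$ are irreducible on $G_{F_1(\zeta_\ell)}$.

Let $S$ be the set of places of $F_1^+$ above $\Sigma$. These split in $F_1=F_1^+E$. The other finite places are unramified in $F_1=F_1^+F$. Also $\ell$ is unramified in $F_1$. Thus $F_1$ and $S$ satisfy the hypotheses of Theorem~\ref{Thm-lift}. We now apply that theorem twice.

\begin{Lem}\label{Lem-s}
The restriction $\overline s|_{G_{F_1}}$ has a lift $s$, unramified outside $S$, such that $(s,\nu)$ is polarized and totally odd, and $s$ is crystalline above $\ell$ with $\HT_\tau(s)=\{0,m\}$ for every $\tau$.
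\end{Lem}

\begin{proof}
The pair $(\overline s,\overline\nu)$ is totally odd by Lemma~\ref{Lem-dihedral}(3). In Theorem~\ref{Thm-lift}, take the local lift $1\oplus\eps^{-m}$ when $v\mid\ell$. At the other places of $S$, take the restriction of the representation induced from the Teichm\"uller lift of $\overline\chi$. This gives the assertion at the chosen places $\widetilde v\mid\ell$. It follows at their conjugates from $s^c\cong s^\vee\otimes\nu$.
\end{proof}

Put
\[
\rho=r|_{G_{F_1}}\otimes s.
\]
This representation is crystalline above $\ell$, with weights $\HT_\tau(r)\cup(\HT_\tau(r)+m)$. They are distinct because $m>h$, and they differ by at most $2h+1$. So $\rho$ is regular and Fontaine--Laffaille. It is irreducible, the pair $(\rho,\mu\nu)$ is polarized, and
\begin{equation}\label{eqn-same}
\sgn_c(\rho,\mu\nu)=\sgn_c(r,\mu)\sgn_c(s,\nu)=\sgn_c(r,\mu).
\end{equation}

\begin{Lem}\label{Lem-second}
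Put $\mu'=\mu\nu\delta_{M/k}$. Then $\overline\rho$ has a lift $\rho'$, unramified outside $S$, such that $(\rho',\mu')$ is polarized and totally odd, and $\rho'$ is crystalline above $\ell$ with $\HT_\tau(\rho')=\HT_\tau(\rho)$ for every $\tau$.
\end{Lem}

\begin{proof}
Tensor the polarization of $\overline r$ with the second polarization of $\overline s$. By \eqref{eqn-reduction} and Lemma~\ref{Lem-dihedral}(3),
\[
\sgn_c(\overline\rho,\overline{\mu'})
=\sgn_c(\overline r,\overline\mu)\,\sgn_c(\overline s,\delta_{M/k}\det\overline s)
=\sgn_c(r,\mu)^2=1.
\]
So Theorem~\ref{Thm-lift} applies with multiplier $\mu'$ and local lifts $\rho|_{G_{F_{1,\widetilde v}}}$. The resulting $\rho'$ is crystalline with the weights of $\rho$ at each chosen place $\widetilde v\mid\ell$. Since $M/k$ splits above $\ell$, the characters $\mu'$ and $\mu\nu$ agree at the $\ell$-adic places. The relations $\rho'^c\cong\rho'^\vee\otimes\mu'$ and $\rho^c\cong\rho^\vee\otimes\mu\nu$ then give the same conclusion at the conjugate places.
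\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm-single}]
Apply Proposition~\ref{Prop-split} to $(\rho',\mu')$, the set $\Sigma$ and the field $AE$. We obtain a totally real field $L$ and, over $F'=F_1L$, a regular algebraic cuspidal polarized representation $\pi$ with $r_\iota(\pi)\cong\rho'|_{G_{F'}}$. The prime $\ell$ is unramified in $F'$, and $p$ splits completely in $F'$. We check the four conditions of Theorem~\ref{Thm-MT} for $\rho|_{G_{F'}}$.

(i) The field $EL$ is linearly disjoint from $A$ over $\Q$. So $\overline\rho$ is irreducible on $G_{F'(\zeta_\ell)}$ by Lemma~\ref{Lem-dihedral}(2). The image of this group is adequate by \eqref{eqn-bounds}.

(ii) By \eqref{eqn-p} and Lemma~\ref{Lem-dihedral}(1), $\overline\rho$ is unramified with scalar Frobenius at every place above $p$. Since $p\not\equiv1\pmod\ell$, it is decomposed generic. Any of these Frobenius elements can serve as $\sigma$.

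(iii) By Lemma~\ref{Lem-second}, $r_\iota(\pi)$ has the same reduction and the same Hodge--Tate weights as $\rho|_{G_{F'}}$. It is crystalline above $\ell$, so $\pi$ is unramified there by local-global compatibility \cite{Car}.

(iv) The weight $a$ of $\pi$ satisfies $a_{\tau,1}-a_{\tau,N}\leq(2h+1)-(N-1)$ for every $\tau$. So the quantity in (iv) is at most $4h+4-2N$, which is less than $\ell-2N$.

Hence $\rho|_{G_{F'}}\cong r_\iota(\Pi)$ for a regular algebraic cuspidal $\Pi$. Proposition~\ref{Prop-sign} gives $\sgn_c(\rho,\mu\nu)=1$ for every $c$. By \eqref{eqn-same}, the pair $(r,\mu)$ is totally odd.
\end{proof}

\section{Oddness of compatible systems}\label{sec-systems}

\subsection{Proof of Theorem~\ref{Thm-system}}

We first show that condition (d) of Theorem~\ref{Thm-single} is automatic at large primes.

\begin{Lem}\label{Lem-center}
There is a constant $C(n,d)$ with the following property. Let $F$ be a number field of degree $d$, let $\ell>C(n,d)$, and let $\overline r:G_F\to\GL_n(\Fl)$ be irreducible. Then the Galois closure of $\overline F^{\ker\ad\overline r}$ over $\Q$ does not contain $\zeta_\ell$.
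\end{Lem}

\begin{proof}
Put $e=nd+1$. Let $\Gamma\subset\GL_e(\Fl)$ be the image of $G_{\Q}$ under $\Ind_{G_F}^{G_{\Q}}\overline r\oplus\overline\eps$. It is the Galois group of the Galois closure of $\overline F^{\ker\overline r}(\zeta_\ell)$ over $\Q$. Let $\widetilde F$ be the Galois closure of $F$, and assume that $\ell>\max(d,3)$.

A normal $\ell$-subgroup of $\Gamma$ fixes $\widetilde F$, and so acts trivially on the irreducible representation $\overline r$. Being normal, it acts trivially on the induced representation too. It is also killed by $\overline\eps$, so it is trivial. By Larsen and Pink \cite[Theorem~0.2]{LP}, the group $\Gamma$ therefore has normal subgroups $\Gamma_2\subset\Gamma_1$ such that:
\begin{itemize}
\item $[\Gamma:\Gamma_1]\leq j$, where $j$ depends only on $e$;
\item $\Gamma_1/\Gamma_2$ is a product of simple groups of Lie type, and in particular is perfect;
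\item $\Gamma_2$ is abelian of order prime to $\ell$.
\end{itemize}
It follows that $\overline\eps(\Gamma_2)=\overline\eps(\Gamma_1)$. So there is $y\in\Gamma_2$ such that $\overline\eps(y)$ has order at least $(\ell-1)/j$.

The group $\Gamma$ permutes the characters of $\Gamma_2$ on $\Fl^{\,e}$, of which there are at most $e$. Hence the centralizer $Z$ of $\Gamma_2$ has index at most $e!$. The element
\[
z=\Big(\prod_{\gamma\in\Gamma/Z}\gamma y\gamma^{-1}\Big)^{[\widetilde F:\Q]}
\]
is central in $\Gamma$ and fixes $\widetilde F$. If $\ell-1>j\,e!\,d!$, then $\overline\eps(z)\neq1$. By Schur's lemma $\overline r(z)$ is scalar, so $z$ fixes $\overline F^{\ker\ad\overline r}$. Since $z$ is central, it fixes all conjugates of this field. It does not fix $\zeta_\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm-system}]
Let $n$ be the rank, and let $h$ bound the differences between elements of each $H_\tau$. Start with the density one set of Proposition~\ref{Prop-res-irr}. Remove the primes which ramify in $F$, lie below $S$, are at most $4\max(n^2,h)+4$, or are at most $C(n',[F:\Q])$ for some $n'\leq n$. Call the remaining set $\mathcal L$. For $\lambda\mid\ell\in\mathcal L$, every irreducible $r\subset r_\lambda$ satisfies (a)--(d), so Theorem~\ref{Thm-single} applies.
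\end{proof}

\subsection{Proof of Corollary~\ref{Cor-main}}

Let $\{(r_\lambda,\mu_\lambda)\}_\lambda$ be as in the corollary, and let $\mathcal L$ be the set just constructed. For an irreducible $r\subset r_\lambda$, put $r^\dagger=(r^c)^\vee\otimes\mu_\lambda$. This is again a constituent of $r_\lambda$. In the pure case, the next lemma is due to Patrikis and Taylor \cite{PT}. We give the argument to show that it does not use oddness.

\begin{Lem}\label{Lem-PT}
There is a place $\lambda\mid\ell\in\mathcal L$ such that $r^\dagger\cong r$ for every irreducible $r\subset r_\lambda$.
\end{Lem}

\begin{proof}
This is clear for an irreducible system, so suppose that the system is pure of weight $w$. By regularity, some $Q_v$ has distinct roots \cite[Lemma~5.3.1]{BLGGT}. Let $D'$ be a finite Galois extension of $\Q$ containing $D$, $F$ and these roots. Choose $\ell\in\mathcal L$, prime to $v$ and unramified in $D'$, whose Frobenius class in $\Gal(D'/\Q)$ is that of complex conjugation. Fix $\lambda\mid\ell$, and let $\sigma\in\Gal(\Ql/\Q_\ell)$ be a Frobenius lift. Then $\sigma$ acts on $D'$ as a complex conjugation.

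Applying $\sigma$ to matrix entries, put $r^*=(\sigma r)^\vee\otimes\eps^{-w}$. Purity gives $r_\lambda^*\cong r_\lambda$, so $r\mapsto r^*$ permutes the constituents of $r_\lambda$. Each root $\alpha$ of $Q_v$ satisfies $q_v^w/\sigma(\alpha)=\alpha$. Thus $r$ and $r^*$ have the same Frobenius eigenvalues at $v$. Since the roots are distinct, $r^*\cong r$.

Let $w'$ be the Hodge--Tate weight of $\mu_\lambda$. For $\tau:F\hookrightarrow\Ql$ we have $\sigma^{-1}\tau=\tau c$, and hence
\[
\HT_\tau(r^*)=w-\HT_{\tau c}(r),\qquad \HT_\tau(r^\dagger)=w'-\HT_{\tau c}(r).
\]
The same formulas for $r_\lambda$ itself show that $w'=w$. So the constituents $r^\dagger$ and $r$ have the same weights. By regularity they are isomorphic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor-main}]
Take $\lambda$ as in Lemma~\ref{Lem-PT}, and write $r_\lambda=\bigoplus_i r_i$ with $r_i$ irreducible. Each $(r_i,\mu_\lambda)$ is polarized, and so is totally odd by Theorem~\ref{Thm-system}. Each $r_i$ is Fontaine--Laffaille, and its reduction is irreducible on $G_{F(\zeta_\ell)}$. By Theorem~\ref{Thm-pol}(2), there are a common extension $F'/F$ and cuspidal polarized representations $\pi_i$ with $r_i|_{G_{F'}}\cong r_\iota(\pi_i)$ and with multiplier $\mu_\lambda$.

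Let $\lambda'$ be any finite place of $D$. Choose $\iota':\overline D_{\lambda'}\cong\C$ inducing the same embedding of $D$ as $\iota$. Comparing Frobenius polynomials gives
\begin{equation}\label{eqn-sum}
r_{\lambda'}|_{G_{F'}}\cong\bigoplus_i r_{\iota'}(\pi_i).
\end{equation}
This proves (2). In the situation of (3), we can take $r_\lambda$ irreducible, so there is only one $\pi_i$. Then (3) follows from the theorem of Caraiani and Le Hung \cite{CLH}: over a totally real field, complex conjugation has trace $0$ or $\pm1$ on the Galois representation of a regular algebraic cuspidal representation.

For (1), fix $\lambda'$. We may choose $F'$ linearly disjoint from the extension cut out by the component group of the Zariski closure of $r_{\lambda'}(G_F)$. The constituents of $r_{\lambda'}$ then stay irreducible on $G_{F'}$. They stay pairwise nonisomorphic by regularity. The value $\mu_\lambda(c)$ is independent of $c$ by \eqref{eqn-change}. The same holds for $\mu_{\lambda'}$, which comes from the same algebraic Hecke character. So it is enough to construct a symmetric polarization of $r_{\lambda'}$ for one $c$.

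By \eqref{eqn-sum} and Theorem~\ref{Thm-BC}, the restriction $r_{\lambda'}|_{G_{F'}}$ has a symmetric polarization. If a constituent $r$ satisfies $r^\dagger\cong r$, then this pairing is perfect on $r$, since there are no multiplicities. Hence $\sgn_c(r,\mu_{\lambda'})=1$.

The other constituents occur in pairs $r,r^\dagger$. For such a pair there is a perfect pairing $b:r\times r^\dagger\to\overline D_{\lambda'}$ with $b(gx,cgc\,y)=\mu_{\lambda'}(g)b(x,y)$. The formula
\[
\langle(x,x'),(y,y')\rangle_c=b(x,y')+b(y,x')
\]
defines a symmetric polarization of $r\oplus r^\dagger$. The orthogonal sum of all these pairings shows that $(r_{\lambda'},\mu_{\lambda'})$ is totally odd.
\end{proof}

\end{document}
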